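\documentclass[11pt]{article}

\usepackage[a4paper,margin=1.05in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\bJ}{\mathbf J}
\newcommand{\Sp}{\mathbf S}
\newcommand{\dd}{\mathsf d}
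\newcommand{\Err}{\mathrm{Err}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Spin-Wave Free-Energy Asymptotics throughout the\\ Ferromagnetic Phase of Quantum Spin Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every finite-range \(\mathrm{SU}(2)\)-invariant quantum spin
system on \(\Z^2\) in the interior of the saturated ferromagnetic phase
satisfies
\[
 \lim_{\beta\to\infty}\beta^2f(\beta)=-\frac{\pi}{24\sqrt{\det D}},
\]
where \(D\) is the magnon stiffness matrix. Klippel proved this for the
nearest-neighbour Heisenberg model \cite{Klippel1} and for nonnegative
Heisenberg couplings \cite{Klippel2}. Here frustrated and multi-spin
interactions are allowed, and the formula can fail on the boundary of the
phase. The result is a case of a theorem valid in every dimension, for
coherent ground states of any compact semisimple group, and without any
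symmetry of the interaction. In general the constant is the largest
free-magnon pressure among the ground states, and the Gibbs states select
the maximizers. The proof bounds the entropy and does not localize the
Hamiltonian.
\end{abstract}

\section{Introduction}

Spin-wave theory describes a ferromagnet at low temperature as an ideal gas
of magnons \cite{Bloch,Dyson,Takahashi}. Its leading prediction for the free
energy depends on the interaction only through the curvature of the magnon
dispersion at zero momentum. One therefore expects it to hold whenever the
ground state is robustly ferromagnetic, including in the presence of
antiferromagnetic bonds, biquadratic terms or ring exchange.

At fixed spin, the prediction was proved for the nearest-neighbour
Heisenberg model by Correggi, Giuliani and Seiringer in three dimensions
\cite{CGS} and by Napi\'orkowski and Seiringer in one dimension \cite{NS}.
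The latter paper also gives the upper bound in two dimensions. Klippel
\cite{Klippel1} supplied the lower bound, and so obtained
\begin{equation}
 \lim_{\beta\to\infty}\beta^2Sf(\beta)=-\frac\pi{24}
 \qquad\text{for}\qquad
 H=\sum_{\langle x,y\rangle\subset\Z^2}(S^2-\Sp_x\cdot\Sp_y).
 \label{eq:known}
\end{equation}
He then treated nonnegative Heisenberg couplings with finite second moment
or power-law decay, uniformly in a magnetic field \cite{Klippel2}. For
large spin see \cite{CG,Benedikter}. Spontaneous magnetization and Bloch's
law in three dimensions have also been established recently, again for
nonnegative Heisenberg couplings \cite{OpenAI1,OpenAI2}.

The sign of the couplings matters in all these arguments. The lower bounds
on the free energy begin by deleting the bonds between boxes, and the loop
representation of \cite{OpenAI1} needs positive weights. A frustrated
ferromagnet has neither property. We remove the sign condition and the
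restriction to Heisenberg pair interactions.

Let \(d\geq1\) and place a finite-dimensional Hilbert space \(V\) at each
site of \(\Z^d\). Let \(X\) be a cube containing \(0,e_1,\ldots,e_d\), let
\(\phi\) be a self-adjoint operator on \(V^{\otimes X}\), and let \(\phi_x\)
be its translate by \(x\). On a discrete torus \(\Lambda\) put
\[
 H_\Lambda:=\sum_{x\in\Lambda}\phi_x,\qquad
 f(\beta):=-\lim_{\Lambda\uparrow\Z^d}\frac1{\beta|\Lambda|}
 \log\Tr e^{-\beta H_\Lambda}.
\]

Suppose first that \(V\) carries spin \(S\) and that \(\phi\) is
\(\mathrm{SU}(2)\)-invariant. The \emph{ferromagnetic phase} is the closed
convex set of such \(\phi\) for which the fully polarized state minimizes
\(\omega(\phi)\) among translation-invariant states \(\omega\). We subtract
a constant so that the polarized state has energy zero. Write \(E(p)\) for
the energy of one reversed spin with momentum \(p\), and \(f(\beta,h)\) for
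the free energy after adding \(h\sum_x(S-S^3_x)\).

\begin{theorem}[Spin-wave free energy in the ferromagnetic phase]
\label{thm:su2}
Let \(d\geq1\) and \(S\in\{\frac12,1,\frac32,\ldots\}\), and let \(\phi\) be
an interior point of the ferromagnetic phase. Then
\(E(p)=p\cdot Dp+O(|p|^3)\) with \(D\) positive definite, and
\[
 \lim_{\beta\to\infty}\ \sup_{h\geq0}
 \left|\beta^{1+d/2}f(\beta,h)
 +\frac{\operatorname{Li}_{1+d/2}(e^{-\beta h})}{(4\pi)^{d/2}\sqrt{\det D}}
 \right|=0,
\]
where \(\operatorname{Li}_a(z)=\sum_{k\geq1}z^k/k^a\). In particular,
\(\beta^2f(\beta)\to-\pi/(24\sqrt{\det D})\) for \(d=2\).
\end{theorem}

The case \(D=SI\) of the nearest-neighbour model is \eqref{eq:known}. The
range of interactions is sharp up to the boundary of the phase. Outside the
phase \(f(\beta)\) has a negative limit, and on the boundary the formula can
fail even when \(D>0\); see Section~\ref{sec:examples}.

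Rotation invariance is not needed either. Let a compact connected
semisimple Lie group \(G\) act unitarily on \(V\), not necessarily
irreducibly. Let \(v\) be a unit highest-weight vector of nonzero weight,
and let \(\cM\) be the orbit of the ray \([v]\). For spin \(S\), this is the
sphere of coherent states. For a finite set \(Y\), let \(P_Y\) project onto
the span of the vectors \((gv)^{\otimes Y}\), \(g\in G\), and put
\(Q_Y:=I-P_Y\). We call \(\phi\) a \emph{stable ferromagnet} if, for some
\(c_0>0\),
\begin{equation}
 \phi P_X=0,\qquad
 \omega(\phi)\geq c_0\,\omega(Q_X)
 \quad\text{for every translation-invariant state }\omega.
 \label{eq:stable}
\end{equation}
We assume neither that \(\phi\geq0\) nor that \(\phi\) commutes with \(G\).
Lattices with a basis are included by grouping the spins of a cell.

Without symmetry a single reversed spin need not be an exact excitation,
and the stiffness is given by a variational formula. For \(m=[gv]\), let
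\(\Omega_m=\bigotimes_{x\in\Z^d}gv\), and let \(\cT_m\subset(gv)^\perp\) be
the tangent space of \(\cM\) at \(m\), which is a complex subspace. For
\(\xi\in\cT_m\), let \(\xi_x\) be \(\Omega_m\) with the factor at \(x\)
replaced by \(\xi\). A vector is \emph{local} if it equals \(gv\) at all
sites outside a finite set. With \(\tau_x\) denoting translation, define
\begin{equation}
 \av{\xi,D_m(p)\xi}:=\inf_u\av{\Phi,\phi\Phi},\qquad
 \Phi=\sum_{x\in\Z^d}Q_X\bigl((p\cdot x)\,\xi_x+\tau_xu\bigr).
 \label{eq:stiffness}
\end{equation}
The infimum is over local \(u\perp\Omega_m\), and the sum has finitely many
nonzero terms. We show in Section~\ref{sec:stiffness} that \(D_m(p)\) is a
Hermitian matrix on \(\cT_m\), quadratic in \(p\), continuous in \(m\), and
bounded below by \(c|p|^2\). The free-magnon pressure above \(m\) is
\[
 \cP(m):=-\frac1{(2\pi)^d}\int_{\R^d}\tr\log\bigl(1-e^{-D_m(p)}\bigr)\,dp.
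\]

\begin{theorem}[Stable ferromagnets]
\label{thm:main}
For every \(d\geq1\) and every stable ferromagnet,
\begin{equation}
 \lim_{\beta\to\infty}\beta^{1+d/2}f(\beta)=-\max_{m\in\cM}\cP(m).
 \label{eq:main}
\end{equation}
Moreover, let \(\omega_\beta\) be any infinite-volume limit of the torus
Gibbs states. Every weak limit point of \(\omega_\beta\) as
\(\beta\to\infty\) is a mixture of the product states \(\Omega_m\) for which
\(\cP(m)\) is maximal.
\end{theorem}

The number of magnon branches is thus \(\dim_\CC\cM\), as predicted by the
counting rule of \cite{WM}. The second assertion is thermal order by
disorder \cite{Villain} at fixed spin. It was previously obtained for
certain reflection-positive models at large spin \cite{BCS}, and it was
predicted for a ferromagnet with exact product ground states in
\cite{Hickey}. Our theorems make no claim about long-range order. Unlike
\cite{Klippel1}, they give no rate of convergence.

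The main step is the lower bound on \(f\), and we obtain it from an upper
bound on the entropy. Entropy is subadditive for any Hamiltonian, so it is
enough to study one box inside the equilibrium state. After a weak
measurement of the local direction of magnetization, the box contains few
magnons. If their occupation numbers exceeded the Bose distribution,
removing some of them would push the free energy of the whole system below
its minimum. This bounds the occupation numbers and hence the entropy.
Integration in the temperature then bounds \(f\).

Several ingredients come from earlier work. Testing equilibrium by a
dissipative perturbation is the idea behind the energy--entropy
inequalities \cite{AS,FV}, which Michoel and Verbeure applied to magnons at
infinite spin \cite{MV}. Formula \eqref{eq:stiffness} and
Lemma~\ref{lem:flux} are quantum versions of the variational formula for the
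diffusion matrix and of Varadhan's theorem on closed forms for non-gradient
lattice gases \cite{Spohn,Varadhan,KL}. Lemma~\ref{lem:reference} follows
\cite{CGS}. We prove each of these in the form we need.

\section{Ground states, magnons, and the stiffness matrix}

This section introduces a reference Hamiltonian \(H^0\) of Heisenberg type,
in terms of which all errors will be measured. We then solve the
minimization problem \eqref{eq:stiffness}.

Constants \(C,c>0\) may depend on the model and may change between lines. We
write \(Q_{xy}:=Q_{\{x,y\}}\) and \(Q_x:=Q_{x+X}\), so that
\(\phi_x=Q_x\phi_xQ_x\). For \(Y\subset\Z^d\), let \(H^0_Y\) be the sum of
\(Q_{xy}\) over the nearest-neighbour bonds in \(Y\).

Conjugating \(\phi\) by \(g^{\otimes X}\) preserves \eqref{eq:stable}. To
work \emph{in the frame} \(m=[gv]\) means to perform this conjugation, after
which \(m=[v]\). We then write \(\Omega,\cT,D\) without subscripts. All
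estimates below are uniform in the frame.

\subsection{The magnon number and the reference Hamiltonian}

Let \(W\subset V\) be the irreducible subspace generated by \(v\), and let
\(\lambda\) be its highest weight. Fix an invariant inner product on the Lie
algebra with \(|\lambda|=1\). Let \(\bJ=(J^a)\) be the self-adjoint
generators on \(W\) belonging to an orthonormal basis, extended by zero to
\(W^\perp\). Put
\[
 n:=I-\av{v,\bJ v}\cdot\bJ,\qquad N_Y:=\sum_{x\in Y}n_x,\qquad
 h_{xy}:=I-\bJ_x\cdot\bJ_y.
\]
For spin \(S\) one has \(\bJ=\Sp/S\) and \(n=1-S^3/S\). In general \(n\)
equals \(1-\av{\lambda,\mu}\) on the weight \(\mu\) of \(W\), and
\(|\mu|\leq1\). Hence \(0\leq n\leq2\) and \(\ker n=\CC v\).

The space \(\cT\) is spanned by the vectors obtained from \(v\) by lowering
along a positive root not orthogonal to \(\lambda\). This gives a linear map
\(F\) from \(\cT\) to the complex span of the \(J^a\) with
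\begin{equation}
 F(\xi)v=\xi,\qquad F(\xi)^*v=0,\qquad [n,F(\xi)]=F(n\xi).
 \label{eq:F}
\end{equation}
Since the range of \(P_Y\) is a \(G\)-invariant subspace of
\(W^{\otimes Y}\),
\begin{equation}
 \Bigl[P_Y,\sum_{x\in Y}Z_x\Bigr]=0
 \qquad\text{for }Z\in\operatorname{span}\{I,J^a\}.
 \label{eq:symmetry}
\end{equation}

\begin{lemma}
\label{lem:reference}
\begin{enumerate}[label=\textup{(\alph*)}]
\item One has \(cQ_{xy}\leq h_{xy}\leq CQ_{xy}\). For every path \(\gamma\)
from \(x\) to \(y\), \(Q_{xy}\leq4|\gamma|\sum_{e\in\gamma}Q_e\).
\item For a cube \(Y\) of side \(r\geq2\), \(Q_Y\leq Cr^2H^0_Y\).
\item There is \(C_0\) such that, for all large \(t\) and every cube \(Y\)
of side at least \(\sqrt t\),
\[
 \log\Tr e^{-tH^0_Y}\leq|Y|\,t^{-d/2}(\log t)^{C_0}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Consider an irreducible component of \(W^{\otimes b}\) with highest weight
\(\mu\). The value of \(N\) on its highest-weight vector is
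\(k=\av{b\lambda-\mu,\lambda}\). It vanishes only for the component
generated by \(v^{\otimes b}\), and is otherwise at least \(c\). With
\(\varrho\) the Weyl vector, the formula for the Casimir operator gives on
this component
\begin{equation}
 \sum_{x\ne y}h_{xy}=\av{b\lambda-\mu,\,b\lambda+\mu+2\varrho}\geq bk,
 \label{eq:casimir}
\end{equation}
because \(b\lambda-\mu\) is a sum of positive roots. The case \(b=2\) shows
that \(h_{xy}\geq0\) has the same kernel as \(Q_{xy}\), which proves the
first claim.

The transposition \(\pi_e\) of two sites fixes the range of \(P_e\), so
\(\|(I-\pi_e)\psi\|\leq2\|Q_e\psi\|\). The product of the transpositions
along all but the last edge of \(\gamma\) conjugates \(Q_{xy}\) to the
projection on the last edge. Telescoping gives
\(\|Q_{xy}\psi\|\leq2\sum_{e\in\gamma}\|Q_e\psi\|\), which completes (a).

Now let \(Y\) be a box with sides between \(r\) and \(2r\). Summing (a) over
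paths that change one coordinate at a time gives
\(\sum_{x\ne y}h_{xy}\leq Cr^2|Y|H^0_Y\). Decompose \(V^{\otimes Y}\) into
multiplets by fixing the set of \(j\) sites in \(W^\perp\), a basis vector
on these sites, and an irreducible component on the others. Let
\(\mathsf k\) act on each multiplet as the value \(k\leq2|Y|\) of \(N_Y\) on
its highest-weight vector. By \eqref{eq:casimir}, on this multiplet
\[
 \sum_{x\ne y}h_{xy}\geq j(|Y|-1)+(|Y|-j)(k-j)\geq c|Y|k.
\]
Hence \(H^0_Y\geq cr^{-2}\mathsf k\), which implies (b).

Each multiplet has dimension at most \(r^C\), by Weyl's dimension formula.
Therefore
\[
 \Tr e^{-tH^0_Y}\leq r^C\Tr e^{-ctN_Y/r^2}
 \leq r^C\bigl(1+Ce^{-c't/r^2}\bigr)^{|Y|}.
\]
For \(r=\lfloor(t/(A\log t))^{1/2}\rfloor\) with \(A\) large, this is at
most \(t^C\). Dividing a larger cube into such boxes proves (c).
\end{proof}

For \(\xi\perp v\), let \(a_x(\xi)\) be the operator \(|v\rangle\langle\xi|\)
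at \(x\), and put \(a(f):=\sum_xa_x(f(x))\). Let \(n^\perp\) be the
projection onto \((\CC v\oplus\cT)^\perp\). The next lemma shows that, at
low energy and small magnon number, close pairs and non-tangent excitations
are rare.

\begin{lemma}
\label{lem:defects}
For distinct sites \(x,y,z\) and a unit vector \(\xi\perp v\),
\begin{gather}
 n_xn_y\leq C(Q_{yz}+n_xn_z),\label{eq:pair}\\
 n_x^\perp+\bigl(a_x(\xi)-a_z(\xi)\bigr)^*\bigl(a_x(\xi)-a_z(\xi)\bigr)
 \leq C(Q_{xz}+n_xn_z).\label{eq:normal}
\end{gather}
For a cube \(Y\) of side at least \(r\geq1\),
\begin{equation}
 r^{-d}\sum_{\substack{x,z\in Y\\0<|x-z|_\infty\leq r}}(Q_{xz}+n_xn_z)
 \leq C\bigl(r^2H^0_Y+r^{-d}N_Y^2\bigr).
 \label{eq:averaged}
\end{equation}
\end{lemma}

\begin{proof}
The first two inequalities compare nonnegative matrices of fixed size, so it
suffices to compare kernels. A vector symmetric in \(y,z\) and annihilated
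by \(n_xn_z\) is annihilated by \(n_xn_y\). This proves \eqref{eq:pair}.

A vector annihilated by \(Q_{xz}\) and \(n_xn_z\) is a multiple of
\(v\otimes v\) plus \(\eta\otimes v+v\otimes\eta\), with \(\eta\perp v\).
The tangent part of \(\eta\) gives a vector in the range of \(P_{xz}\). For
\(\eta\perp\CC v\oplus\cT\), the expectation of \(h_{xz}\) in
\(\eta\otimes v+v\otimes\eta\) is \(2\av{\eta,n\eta}\), which is positive
unless \(\eta=0\). Thus \(\eta\in\cT\), and \eqref{eq:normal} follows.

Inequality \eqref{eq:averaged} follows by summing
Lemma~\ref{lem:reference}(a).
\end{proof}

\subsection{Correctors and the stiffness matrix}
\label{sec:stiffness}

Let \(\cK\) be the range of \(Q_X\) in the Hilbert space generated by the
local vectors. For local \(u\perp\Omega\) and \(\xi\in\cT\), define elements
of \(\cK\) by
\[
 \dd u:=\sum_xQ_X\tau_xu,\qquad
 \iota_i\xi:=\sum_xx_i\,Q_X\xi_x,\qquad
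 \delta_i\xi:=\xi_{e_i}-\xi_0.
\]
The last vector belongs to \(\cK\) because it is odd under a transposition
in \(X\). Let \(\cK_0\) be the closure of \(\{\dd u\}\). Put
\(\cK_1:=\cK_0+\sum_i\iota_i\cT\), a closed subspace, and
\(\iota_p:=\sum_ip_i\iota_i\). Direct computation gives
\begin{equation}
 \delta_i\xi\perp\cK_0,\qquad
 \av{\iota_k\xi',\delta_i\xi}=\mathbf 1_{\{k=i\}}\av{\xi',\xi}.
 \label{eq:duality}
\end{equation}

We claim that
\begin{equation}
 \av{\Phi,\phi\Phi}\geq c_0\|\Phi\|^2
 \qquad\text{for }\Phi\in\iota_p\xi+\cK_0,\quad p\in\R^d,\ \xi\in\cT.
 \label{eq:coercive}
\end{equation}
Indeed, repeat a local vector \(\varphi\) periodically, with wide corridors
in the state \(v\), and average over translations. Then \eqref{eq:stable}
gives \(\sum_x\av{\varphi,(\phi_x-c_0Q_x)\varphi}\geq0\). Apply this to
\[
 \varphi=\sum_{y\in[0,r)^d}e^{\mathrm i\theta p\cdot y}\,
 \tau_y\bigl((\mathrm i\theta)^{-1}\xi_0+u\bigr).
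\]
Divide by \(r^d\), let \(r\to\infty\), and then let \(\theta\to0\). Since
\(\sum_yQ_X\xi_y=0\), we obtain \eqref{eq:coercive} for
\(\Phi=\iota_p\xi+\dd u\), and hence in general.

In particular \(\phi\) is coercive on \(\cK_0\). There are therefore unique
linear maps \(\Psi_i:\cT\to\cK\) with
\[
 \Psi_i\xi\in\iota_i\xi+\cK_0,\qquad\phi\Psi_i\xi\perp\cK_0,
\]
and they depend continuously on the frame. The minimizer in
\eqref{eq:stiffness} is \(\sum_ip_i\Psi_i\xi\). Hence
\[
 D(p)=\sum_{k,i}p_kp_iD_{ki},\qquad
 D_{ki}:=\Psi_k^*\phi\Psi_i=\iota_k^*\phi\Psi_i.
\]
By \eqref{eq:duality} and \eqref{eq:coercive}, \(D(p)\geq c|p|^2\). By
\eqref{eq:duality} again,
\begin{equation}
 \phi\Psi_i\xi-\sum_k\delta_kD_{ki}\xi\ \perp\ \cK_1.
 \label{eq:residual}
\end{equation}

\section{An equation of motion for dressed magnons}
\label{sec:dressed}

We now construct creation operators \(A(f)^*\) that act almost linearly
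under commutation with \(H\). They are built from local approximations of
\(\Psi_i\). The first task is to show that the vector in
\eqref{eq:residual} becomes small, relative to \(H^0\), after spatial
averaging.

\subsection{Averaging the residual flux}

Fix a nonzero, nonnegative \(w\in C_c^\infty((0,1)^d)\). Let \(w_r\) be the
probability vector on \(Y_r:=[0,r)^d\cap\Z^d\) proportional to \(w(x/r)\).

\begin{lemma}
\label{lem:flux}
Let \(j\in\cK\) be local, and let \(j_1\) be its projection onto \(\cK_1\).
With \(C\) independent of \(j\),
\[
 \limsup_{r\to\infty}\ \sup\Bigl\{
 \Bigl|\Bigl\langle\varphi,\sum_xw_r(x)\tau_xj\Bigr\rangle\Bigr|:\
 \varphi\in V^{\otimes Y_r},\ \av{\varphi,H^0_{Y_r}\varphi}\leq r^d\Bigr\}
 \leq C\|j_1\|.
\]
\end{lemma}

\begin{proof}
Take maximizers \(\varphi_r\), extended by \(v\) outside \(Y_r\). The
operators \(H^0_{Y_r}\), \(N_{Y_r}\) and \(P_{Y_r}\) commute. We may
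therefore assume that \(P_{Y_r}\varphi_r=0\) and that \(\varphi_r\) lies in
the subspace \(N_{Y_r}\leq k\), where \(k\) depends only on \(j\). By
Lemma~\ref{lem:reference}(b), \(\|\varphi_r\|^2\leq Cr^{d+2}\). The
quantity to be bounded is \(|\av{\Xi_r,j}|\), where
\[
 \Xi_r:=\sum_xw_r(x)\tau_{-x}Q_x\varphi_r\in\cK.
\]
Cauchy--Schwarz gives \(\|\Xi_r\|\leq C\), independently of \(k\). It
suffices to prove that every weak limit point of \(\Xi_r\) lies in
\(\cK_1\).

Use a product basis adapted to \(\CC v\), \(\cT\) and their orthogonal
complement. Let \(\Theta\) multiply a basis vector by the minimum of \(w_r\)
over its excited sites, with \(\Theta\Omega=0\). Put
\(u_r:=\Theta\varphi_r\). Then \(Q_xu_r=0\) unless \(x+X\subset Y_r\). On
vectors with an excitation in \(x+X\), the operator \(\Theta\) differs by
\(O(r^{-d-1})\) from an operator acting outside \(x+X\). Thus
\[
 \|Q_xu_r\|\leq Cr^{-d}\|Q_x\varphi_r\|
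 +Cr^{-d-1}\|N_{x+X}^{1/2}\varphi_r\|.
\]
Summing over \(x\) shows that \(\dd u_r\) is bounded in \(\cK\).

For a local \(\psi\in\cK\) we have
\begin{equation}
 \av{\psi,\dd u_r-\Xi_r}
 =\sum_x\av{\tau_x\psi,(\Theta-w_r(x))\varphi_r}.
 \label{eq:difference}
\end{equation}
Expand \(\psi\) in the product basis. A basis vector \(\psi'\) contributes
at most
\(C_\psi r^{-d/2-1}(\sum_x|\av{\tau_x\psi',\varphi_r}|^2)^{1/2}\). Suppose
that \(\psi'\) has two excited sites or a non-tangent excitation. Average
\eqref{eq:pair} or \eqref{eq:normal} over \(z\) within distance \(\sqrt r\),
and use \eqref{eq:averaged}. This gives
\[
 \sum_x|\av{\tau_x\psi',\varphi_r}|^2
 \leq C_\psi\bigl(r^{d+1}+k^2r^{-d/2}r^{d+2}\bigr)=o(r^{d+2}),
\]
so such a vector contributes \(o(1)\).

The remaining part of \(\psi\) has the form \(\sum_y\eta(y)_y\) with
\(\eta(y)\in\cT\). Let \(\varphi_r^{(1)}(x)\in\cT\) be the corresponding
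amplitudes of \(\varphi_r\). By Taylor's formula, the contribution of this
part to \eqref{eq:difference} is
\[
 \sum_{x,y}\bigl(w_r(x)-w_r(x-y)\bigr)\av{\eta(y),\varphi_r^{(1)}(x)}
 =\sum_i\av{\psi,\iota_i\xi_r^i}+O(r^{-1}).
\]
Here the vectors \(\xi_r^i:=\sum_x\partial_iw_r(x)\varphi_r^{(1)}(x)\) are
bounded. Hence \(\dd u_r-\Xi_r-\sum_i\iota_i\xi_r^i\) tends weakly to zero,
which proves the claim.
\end{proof}

Fix \(\epsilon>0\). Choose linear maps \(u_i\) from \(\cT\) to local vectors
orthogonal to \(\Omega\), and put
\[
 \widetilde\Psi_i:=\iota_i+\dd u_i,\qquad
 j_i:=\phi\widetilde\Psi_i-\sum_k\delta_kD_{ki},\qquad
 \bar\jmath_i:=\sum_yw_r(y)\tau_yj_i.
\]
By \eqref{eq:residual} and Lemma~\ref{lem:flux}, we can choose first \(u_i\)
and then \(r\) so that, for every \(\xi\in\cT\),
\begin{equation}
 \|\widetilde\Psi_i-\Psi_i\|\leq\epsilon,\qquad
 |\bar\jmath_i\xi\rangle\langle\bar\jmath_i\xi|
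 \leq\epsilon^2|\xi|^2r^{-d}H^0_{Y_r}\quad\text{on }V^{\otimes Y_r}.
 \label{eq:corrector}
\end{equation}
A choice that works with \(\epsilon/2\) in one frame works with \(\epsilon\)
in all nearby frames, because \(j_i\xi\in\cK\) varies continuously. By
compactness of \(G\), finitely many choices suffice.

\subsection{Dressed creation operators}

Let \(B\) be a cube of side \(\ell\geq\sqrt\beta\), and write \(N:=N_B\). We
call \(f:\Z^d\to\cT\) a \emph{thermal wave} if it is supported in \(B\) at
distance at least \(c\ell\) from the boundary, and if its forward
differences satisfy
\[
 |\nabla^kf|\leq C\ell^{-d/2}\beta^{-k/2},\qquad k=0,1,2.
\]
In the rest of this section \(\beta\) is large, and constants may depend on
\(\epsilon\) and on the constants in this definition.

For a local vector \(u\) supported in a cube \(Y\), let
\(|u\rangle\langle\Omega|_{x+Y}\) be the translate by \(x\) of the rank-one
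operator on \(V^{\otimes Y}\), acting as the identity elsewhere. Fix a cube
\(Y\) supporting all \(u_i\xi\), and define
\[
 A(f)^*:=\sum_xF(f(x))_x
 +\sum_{x,i}|u_i\nabla_if(x)\rangle\langle\Omega|_{x+Y}.
\]
We shall use the norm
\(\|\psi\|_*^2:=\av{\psi,(1+N+\beta H^0_B)\psi}\).

\begin{lemma}
\label{lem:ccr}
Let \(f,f'\) be thermal waves, \(A=A(f)\) and \(A'=A(f')\). Then
\begin{gather}
 \|A\psi\|+\|A^*\psi\|\leq C\|(1+N)^{1/2}\psi\|,\qquad
 \|(A-a(f))\psi\|\leq C\beta^{-1/4}\|(1+N)\psi\|,\label{eq:size}\\
 \bigl\|\bigl([A,A'^*]-\av{f,f'}\bigr)\psi\bigr\|+\|[A,A']\psi\|
 \leq C\beta^{-1/4}\|(1+N)^{1/2}\psi\|,\label{eq:ccr}\\
 \|A\psi\|_*\leq C\|(1+N)^{1/2}\psi\|_*.\label{eq:energy-A}
\end{gather}
\end{lemma}

\begin{proof}
If each \(O_x\) is supported within a bounded distance of \(x\) and
\(O_x\Omega=0\), then Cauchy--Schwarz gives
\begin{equation}
 \Bigl\|\sum_xO_x\psi\Bigr\|
 \leq C\Bigl(\sum_x\|O_x\|^2\Bigr)^{1/2}\|N^{1/2}\psi\|.
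 \label{eq:annihilation}
\end{equation}
The commutator of this sum with its adjoint has norm at most
\(C\sum_x\|O_x\|^2\). The adjoint therefore satisfies the same bound with
\(1+N\) in place of \(N\). This proves the first estimate. It also shows
that the corrector part of \(A\) is smaller by a factor \(\beta^{-1/2}\).

By \eqref{eq:F}, the operator \(F(\xi)^*-|v\rangle\langle\xi|\) annihilates
\(v\) and preserves \(v^\perp\). The corresponding part of \(A-a(f)\) thus
preserves the set of excited sites and contributes at most
\(C\ell^{-d/2}\|N\psi\|\). Since \(\ell^{-d/2}\leq\beta^{-1/4}\), this
proves \eqref{eq:size}.

In \eqref{eq:ccr}, the terms containing a corrector have total norm
\(O(\beta^{-1/2})\). The others form a sum of one-site operators of norm
\(O(\ell^{-d})\) with zero expectation in \(v\). Each of these is of the
form \(O_x+O_x'^*\) with \(O_xv=O_x'v=0\), so \eqref{eq:annihilation} and
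its adjoint version apply.

Finally, \(A\) is a sum of boundedly many components \(A^{(q)}\), where
\(A^{(q)}\) lowers \(N\) by exactly \(q>0\) and obeys
\eqref{eq:annihilation}. Hence \(\|N^{1/2}A\psi\|\leq C\|N\psi\|\). For a
bond \(e\subset B\), \eqref{eq:symmetry} gives \([Q_e,N]=0\) and
\(\|[Q_e,A]\|\leq C\ell^{-d/2}\beta^{-1/2}\). Therefore
\[
 \sum_{e\subset B}\|Q_eA\psi\|^2
 \leq C\av{\psi,NH^0_B\psi}+C\beta^{-1}\|\psi\|^2,
\]
which proves \eqref{eq:energy-A}.
\end{proof}

\begin{proposition}[Equation of motion]
\label{prop:motion}
Let \(H=\sum_x\phi_x\) and \(\cD:=\sum_{k,i}\nabla_k^*D_{ki}\nabla_i\). For
every thermal wave \(f\),
\begin{align}
 [H,A(f)^*]&=a(\cD f)^*+\sum_{x,i}R_{x,i}(\nabla_if(x))+\Err,
 \label{eq:motion}\\
 [H^0_B,A(f)^*]&=\sum_{x,i}R^0_{x,i}(\nabla_if(x))+\Err^0.
 \label{eq:motion0}
\end{align}
The local operators \(R_{x,i}(\xi)\) and \(R^0_{x,i}(\xi)\) are linear in
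\(\xi\) and do not depend on \(f\). Summed over the \(x\) for which they are
supported in \(B\), they satisfy
\begin{equation}
 \sum_xR_{x,i}(\xi)R_{x,i}(\xi)^*\leq\epsilon^2|\xi|^2H^0_B,\qquad
 \sum_xR^0_{x,i}(\xi)R^0_{x,i}(\xi)^*\leq C|\xi|^2H^0_B.
 \label{eq:R}
\end{equation}
Both error terms satisfy
\(|\av{\psi,\Err\,\psi'}|\leq C\beta^{-5/4}\|\psi\|_*\|\psi'\|_*\).
\end{proposition}

\begin{proof}
Let \(\Pi_x\) denote the projection onto \(\bigotimes v\) on a sufficiently
large cube of bounded size around \(x\), and put \(\Pi_x^\perp=I-\Pi_x\).
Then \(\sum_x\|Q_x\psi\|^2\leq C\beta^{-1}\|\psi\|_*^2\) and
\(\sum_x\|\Pi_x^\perp\psi\|^2\leq C\|\psi\|_*^2\), where \(x\) runs over a
bounded neighbourhood of the support of \(f\). The required error bound
therefore holds for sums over \(x\) of operators of the four types
\begin{equation}
 \frac{Q_xOQ_x}{\ell^{d/2}},\qquad
 \frac{Q_xO\Pi_x^\perp}{\ell^{d/2}\beta^{1/2}},\qquad
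 \frac{\Pi_x^\perp OQ_x}{\ell^{d/2}\beta^{1/2}},\qquad
 \frac{Q_xO}{\ell^{d/2}\beta},\qquad\|O\|\leq C.
 \label{eq:types}
\end{equation}

Write the sum of the terms of \(A(f)^*\) that meet \(x+X\) as
\[
 \sum_{y\in x+X}F(f(x))_y+A_x^*.
\]
Then \(\|A_x^*\|\leq C\ell^{-d/2}\beta^{-1/2}\) and \(\Pi_xA_x^*=0\). The
first summand commutes with \(Q_x\), so its commutator with \(\phi_x\) is of
the first type. Next,
\[
 [\phi_x,A_x^*]=\phi_xA_x^*\Pi_x+\phi_xA_x^*\Pi_x^\perp
 -\Pi_x^\perp A_x^*\phi_x,
\]
and the last two terms are of the second and third type. Let \(x+Y'\) be the
cube defining \(\Pi_x\), and take \(Y'\supset Y_r\). Taylor expansion of
\(f\) about \(x\) gives, up to a term of the fourth type,
\begin{equation}
 Q_xA_x^*\Pi_x
 =\sum_i|\widetilde\Psi_i\nabla_if(x)\rangle\langle\Omega|_{x+Y'}.
 \label{eq:taylor}
\end{equation}
Applied to the interaction \(\sum_kQ_{\{0,e_k\}}\), these steps prove
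\eqref{eq:motion0}. The bound on \(R^0_{x,i}\) holds because its range lies
in that of \(Q_x\).

For \eqref{eq:motion}, insert
\(\phi\widetilde\Psi_i=\sum_k\delta_kD_{ki}+j_i\). We have
\(|\delta_k\xi\rangle\langle\Omega|_{x+Y'}=Z\Pi_x\), where
\(Z=a_{x+e_k}(\xi)^*-a_x(\xi)^*\). The operator \(Z\) is odd under a
transposition, so \(P_{x+X}ZP_{x+X}=0\). Also \(\Pi_xZ=0\). Hence
\[
 Z-Z\Pi_x=Q_xZ\Pi_x^\perp+\Pi_x^\perp P_{x+X}ZQ_x.
\]
We may thus replace \(Z\Pi_x\) by \(Z\). Summation by parts then produces
\(a(\cD f)^*\).

Set \(R_{x,i}(\xi):=|\bar\jmath_i\xi\rangle\langle\Omega|_{x+Y'}\), so that
\eqref{eq:corrector} gives the first bound in \eqref{eq:R}. For
\(y\in Y_r\), compare
\[
 |\tau_yj_i\nabla_if(x)\rangle\langle\Omega|_{x+Y'}
 \qquad\text{with}\qquad
 |j_i\nabla_if(x+y)\rangle\langle\Omega|_{x+y+Y'}.
\]
Both have range in that of \(Q_{x+y}\). Changing the argument of
\(\nabla_if\) costs a term of the fourth type. After this change the two
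operators agree on \(\bigotimes v\) over a larger cube, so they differ by a
term of the second type. Summing over \(x\) and averaging over \(y\) with
weight \(w_r\) proves \eqref{eq:motion}.
\end{proof}

\subsection{The upper bound on the free energy}

Put \(b(y):=-\log(1-e^{-y})\) and
\(\Sigma(\nu):=(1+\nu)\log(1+\nu)-\nu\log\nu\). The function \(\Sigma\) is
increasing and concave, and
\begin{equation}
 \Sigma(\nu)\leq y\nu+b(y)\quad(y>0),
 \qquad\text{with equality at }\nu=(e^y-1)^{-1}.
 \label{eq:legendre}
\end{equation}

\begin{proposition}
\label{prop:trial}
For every \(m\in\cM\),
\(\limsup_{\beta\to\infty}\beta^{1+d/2}f(\beta)\leq-\cP(m)\).
\end{proposition}

\begin{proof}
Work in the frame \(m\). Fix \(L\geq1\) and \(\epsilon>0\), and put
\(\ell=\lceil L\sqrt\beta\rceil\). Take thermal waves
\(f_j(x)=\ell^{-d/2}\mathsf f_j(x/\ell)\) with fixed
\(\mathsf f_j\in C_c^\infty((0,1)^d;\cT)\). Consider a fixed finite family
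of vectors
\[
 \Phi=A(f_1)^*\cdots A(f_k)^*\Omega.
\]
They lie in a subspace on which \(N\) is bounded. By \eqref{eq:ccr} and
\(A(f)\Omega=0\), their Gram matrix converges to that of the corresponding
vectors in bosonic Fock space.

Let \(\Phi^{(j)}\) be \(\Phi\) with the \(j\)-th factor omitted. Commuting a
bounded local operator past one factor costs \(O(\ell^{-d/2})\). In
particular \(\|\Pi_x^\perp\Phi^{(j)}\|=O(\ell^{-d/2})\). Commute \(Q_x\) to
the right in \(Q_x\Phi\), and move each resulting commutator to the left.
With \eqref{eq:taylor} we get, uniformly in \(x\),
\[
 Q_x\Phi=\sum_{j,i}
 |\widetilde\Psi_i\nabla_if_j(x)\rangle\langle\Omega|_{x+Y'}\Phi^{(j)}
 +o(\ell^{-d/2}\beta^{-1/2}).
\]
Consequently
\(\beta\av{\Phi,H\Phi'}=\beta\sum_x\av{Q_x\Phi,\phi_xQ_x\Phi'}\) converges
to the matrix element of the second quantization of the Dirichlet operator
\[
 \mathfrak h=\widetilde D(-\mathrm i\nabla/L)\ \text{ on }(0,1)^d,\qquad
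 \widetilde D(p):=\sum_{k,i}p_kp_i\widetilde\Psi_k^*\phi\widetilde\Psi_i.
\]
Fill the lattice with copies of \(B\), separated by corridors in the state
\(v\) that are wider than \(X\). Apply the Gibbs variational principle to
products of states on the trial space, and then enlarge the trial space.
This gives
\[
 \liminf_{\beta\to\infty}\bigl(-\beta^{1+d/2}f(\beta)\bigr)
 \geq L^{-d}\tr b(\mathfrak h).
\]

To bound the trace, take \(\zeta\in C_c^\infty((0,1)^d)\) with values in
\([0,1]\), and a compact annulus \(\mathcal A\) not containing \(0\). Let
\(\Gamma\) be the Fourier multiplier
\(\mathbf 1_{\mathcal A}(p)(e^{\widetilde D(p)}-1)^{-1}\), with
\(p=-\mathrm i\nabla/L\). Jensen's inequality gives
\(\tr\Sigma(\zeta\Gamma\zeta)\geq\tr\zeta\Sigma(\Gamma)\zeta\). Hence
\[
 \tr b(\mathfrak h)
 \geq\tr\Sigma(\zeta\Gamma\zeta)-\tr\mathfrak h\zeta\Gamma\zeta
 \geq\frac{L^d\|\zeta\|_2^2}{(2\pi)^d}
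 \int_{\mathcal A}\tr b(\widetilde D(p))\,dp-O(L^{d-1}).
\]
Let \(L\to\infty\), \(\zeta\uparrow1\),
\(\mathcal A\uparrow\R^d\setminus\{0\}\), and finally \(\epsilon\to0\).
\end{proof}

\section{From the equation of motion to the sharp entropy}
\label{sec:entropy}

Let \(\rho\) be the Gibbs state on \(\Lambda\). Write \(\cS(\cdot)\) for the
von Neumann entropy and \(\cS(\cdot\|\cdot)\) for the relative entropy. Our
aim is a sharp upper bound on \(s:=\cS(\rho)/|\Lambda|\). The torus is taken
large at fixed \(\beta\), and we omit errors that vanish as
\(\Lambda\uparrow\Z^d\).

Put \(e:=\av{Q_X}_\rho\). Since \(\Tr e^{-\beta H_\Lambda}\geq1\), condition
\eqref{eq:stable} gives \(s\geq\beta\av\phi_\rho\geq c_0\beta e\).
Subadditivity, the variational principle and Lemma~\ref{lem:reference}(c)
give \(s\leq tde+t^{-d/2}(\log t)^{C_0}\). Choosing \(t=c_0\beta/(2d)\), we
obtain the rough bound
\begin{equation}
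 c_0\beta e\leq s\leq C\beta^{-d/2}(\log\beta)^{C_0}.
 \label{eq:rough}
\end{equation}
From now on
\[
 \ell:=\lceil\beta^{1/2}(\log\beta)^3\rceil,\qquad
 B:=[0,\ell)^d\cap\Z^d,\qquad
 M:=\ell^d\beta^{-d/2},\qquad
 \cE:=1+\beta H^0_B+\beta\ell^{-2}N.
\]
The number \(M\) of thermal volumes in \(B\) is of order
\((\log\beta)^{3d}\).

\subsection{Measuring the local direction}

We first replace \(\rho\) by an ensemble of states, each having a definite
direction in \(B\). The cost in relative entropy is small compared with
\(M\).

\begin{proposition}
\label{prop:ensemble}
For large \(\beta\) there is a random pair \((\sigma,m)\) with finitely many
values, where \(\sigma\) is a state on \(\Lambda\) and \(m\in\cM\), such that
the following holds. Here \(N\) and \(\cE\) are taken in the frame \(m\).
\begin{enumerate}[label=\textup{(\alph*)}]
\item \(\EE\,\cS(\sigma\|\rho)\leq C\log\beta\), and
\(\cS(\rho|_{B'})\leq\EE\,\cS(\sigma|_{B'})+C\log\beta\) for every
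\(B'\subset B\).
\item \(\EE\av\cE_\sigma\leq C(\ell^ds+1)\).
\item With probability at least \(1-(\log\beta)^{-C_0-1}\), the state
\(\sigma\) is supported in the subspace \(N\leq3(\log\beta)^{C_1}\), where
\(C_1\) is a constant.
\item For every local observable \(O\),
\(\av O_\rho=\EE\av{\Omega_m,O\Omega_m}+o(1)\).
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{A weak measurement.} Let \(\mathsf Y=\sum_x\chi(x)Z_x\), where
\(Z\in\operatorname{span}\{I,J^a\}\) is self-adjoint with \(\|Z\|\leq C\),
\(0\leq\chi\leq1\) and \(|\nabla\chi|\leq C/\ell\). Fix a real even
\(\gamma\in C_c^\infty(-1,1)\) with \(\|\gamma\|_2=1\). To measure
\(\mathsf Y\) with precision \(\varsigma\) means to use the Kraus operators
\(\varsigma^{-1/2}\gamma((\mathsf Y-y)/\varsigma)\), \(y\in\R\), and to
record \(y\) rounded to the nearest multiple of \(\varsigma\).

By Plancherel's theorem, the state averaged over outcomes is the average of
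the initial state conjugated by \(e^{\mathrm i\theta\mathsf Y}\). Here
\(\theta\) is a symmetric random variable of variance \(C\varsigma^{-2}\).
These unitaries are tensor products over sites, so this averaging does not
decrease the entropy of any region. There are at most \(\ell^C\) outcomes in
our applications. Conditioning on the outcome therefore lowers the mean
entropy of any region by at most \(C\log\ell\).

We next bound the change in energy. For a given \(x\), write
\[
 \mathsf Y_x:=\sum_{y\in x+X}\chi(y)Z_y=\chi(x)\sum_{y\in x+X}Z_y+Z',
 \qquad
 \mathsf c:=\cos\theta\mathsf Y_x-I,\qquad
 \mathsf s:=\sin\theta\mathsf Y_x.
\]
Averaging over \(\pm\theta\) changes \(\phi_x\) by
\(\mathsf s\phi_x\mathsf s+\mathsf c\phi_x\mathsf c
+\mathsf c\phi_x+\phi_x\mathsf c\). The operator \(\mathsf Y_x-Z'\) commutes
with \(Q_x\) and with \(Z'\). Hence
\begin{align*}
 \|Q_x\mathsf s\psi\|&\leq C|\theta|\,(\|Q_x\psi\|+\|Z'\psi\|),\\
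 \|Q_x\mathsf c\psi\|&\leq C\min\{|\theta|,\theta^2\}\,(\|Q_x\psi\|+\|Z'\psi\|).
\end{align*}
The mean energy thus increases by at most
\begin{equation}
 C\varsigma^{-2}\sum_x\av{Q_x+\ell^{-2}Z_x^2},
 \label{eq:cost}
\end{equation}
where \(x\) runs over a bounded neighbourhood of the support of \(\chi\).

\emph{The direction.} Let \(B^+\) be the cube of side \(3\ell\) concentric
with \(B\). For each generator \(J^a\) choose a cube \(B_a\) of side
\(\ell\). Take these cubes disjoint from each other and from \(B^+\), and
within distance \(C\ell\) of \(B\). Let \(\chi_a\) be a rescaled bump
function supported in the interior of \(B_a\). Measure the commuting
operators \(\mathsf Y_a=\sum_x\chi_a(x)J^a_x\) with precision
\(\ell^{d/2}\). By \eqref{eq:cost} and \eqref{eq:rough}, the energy cost is
\(C(e+\ell^{-2})=o(1/\beta)\).

Let \(\bar\bJ\) be the average of \(\bJ_x\) over \(B^+\), and put
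\(\bar{\mathsf Y}_a=\mathsf Y_a/\sum_x\chi_a(x)\). For real coefficients
\(k_x\),
\[
 \Bigl(\sum_xk_x\bJ_x\Bigr)^2
 =\Bigl(\sum_xk_x\Bigr)^2-\sum_{x\ne y}k_xk_yh_{xy}+O(\|k\|_2^2).
\]
Moreover \(\av{h_{xy}}_\rho\leq C|x-y|^2e\) by
Lemma~\ref{lem:reference}(a). Using coefficients of sum one and of sum
zero, we find
\begin{equation}
 \av{1-\bar\bJ^2}_\rho+\sum_a\av{(\bar J^a-\bar{\mathsf Y}_a)^2}_\rho
 \leq C(\ell^2e+\ell^{-d}).
 \label{eq:alignment}
\end{equation}
The operators in \eqref{eq:alignment} commute with the measurements, so
their mean values are unchanged. Given the outcome, each
\(\bar{\mathsf Y}_a\) lies within \(C\ell^{-d/2}\) of a number \(z_a\).

Let \(\mathbf b\) be the conditional expectation of \(\bar\bJ\). The largest
eigenvalue of \(\mathbf b\cdot\bJ\) is attained at some \(gv\), as one sees
by conjugating \(\mathbf b\) into the dominant Weyl chamber. Put
\(m:=[gv]\). Then \(\mathbf b\cdot\av{gv,\bJ gv}\geq|\mathbf b|^2\). In the
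frame \(m\), the conditional state therefore satisfies
\[
 \frac{\av{N_{B^+}}}{|B^+|}\leq1-|\mathbf b|^2
 =\av{1-\bar\bJ^2}+\av{(\bar\bJ-\mathbf b)^2}
 \leq\av{1-\bar\bJ^2}+\sum_a\av{(\bar J^a-z_a)^2}.
\]
Averaging over outcomes gives
\begin{equation}
 \EE\av{N_{B^+}}\leq C(\ell^{d+2}e+1)\leq(\log\beta)^C.
 \label{eq:few}
\end{equation}
So far the mean state in \(B\) is unchanged. Averaging \(O\) over its
translates in \(B\) and using \eqref{eq:few} proves (d).

\emph{The number cutoff.} Take \(\chi\) equal to one on \(B\) and vanishing
within distance \(\ell/2\) of the complement of \(B^+\). In the frame \(m\),
measure \(\sum_x\chi(x)n_x\) with precision
\(\varsigma=(\log\beta)^{C_1}\), and let \(\sigma\) be the resulting
conditional state. For large \(C_1\), the mean energy cost is at most
\(1/\beta\), by \eqref{eq:cost} and \eqref{eq:few}. Since
\[
 \cS(\sigma\|\rho)=\beta(\av H_\sigma-\av H_\rho)-\cS(\sigma)+\cS(\rho),
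\]
this proves (a). The measured operator commutes with \(\cE\), so (b) follows
from \eqref{eq:few} and \(c_0\beta e\leq s\). Markov's inequality and
\eqref{eq:few} show that the recorded outcome is at most \(\varsigma\) with
the probability stated in (c). On this event \(N\leq3\varsigma\).
\end{proof}

\subsection{Entropy and occupation numbers}

Call a state \emph{dilute} if
\(\av{(1+N)^k}\leq C_k(\log\beta)^{C_1k}\) for every \(k\). Put
\(\nu(f):=\av{a(f)^*a(f)}\). For
\(p\in(2\pi/\ell)\Z^d\cap(-\pi,\pi]^d\), let
\(\mathrm e_p(x):=\ell^{-d/2}e^{\mathrm ip\cdot x}\). For
\(\zeta\in C_c^\infty((0,1)^d)\), let \(\zeta_\ell(x):=\zeta(x/\ell)\). We
apply vector inequalities to a mixed state \(\sigma\) by taking
\(\psi=\sigma^{1/2}\) with the Hilbert--Schmidt norm.

\begin{lemma}
\label{lem:one-body}
Every dilute state satisfies, for any unit vectors \(\xi_p\perp v\),
\begin{equation}
 \sum_p\min\{\beta|p|^2,\beta^{1/4}\}\,\nu(\zeta_\ell\mathrm e_p\xi_p)
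 \leq C_\zeta\av\cE,\qquad
 \sum_{x\in B}\av{n_x^\perp}\leq C\beta^{-1/4}\av\cE.
 \label{eq:one-body}
\end{equation}
\end{lemma}

\begin{proof}
Put \(r=\lceil\beta^{3/8}\rceil\). For \(Y=B\), the expectation of the
right-hand side of \eqref{eq:averaged} is at most \(C\beta^{-1/4}\av\cE\).
With \eqref{eq:normal}, this proves the second bound.

For the first bound, it suffices to treat a fixed \(\xi\) from an
orthonormal basis of \(v^\perp\). For \(0<|z|_\infty\leq r\), Parseval's
identity and \eqref{eq:normal} give
\[
 \sum_p|e^{\mathrm ip\cdot z}-1|^2\nu(\zeta_\ell\mathrm e_p\xi)
 \leq C_\zeta\sum_{x,x+z\in B}\av{Q_{x,x+z}+n_xn_{x+z}}
 +C_\zeta r^2\ell^{-2}\av N.
\]
The average of \(|e^{\mathrm ip\cdot z}-1|^2\) over these \(z\) is at least
\(c\min\{r^2|p|^2,1\}\). Average over \(z\), use \eqref{eq:averaged}, and
multiply by \(\beta/r^2\).
\end{proof}

Fix \(\delta\in(0,\frac12)\). Choose \(\zeta\) with values in \([0,1]\) such
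that \(\zeta_\ell=1\) on a cube \(B'\) with \(|B'|\geq(1-\delta)\ell^d\).
Given \(K>1\), a \emph{mode} is a pair \(\alpha=(p,\xi)\), where
\(K^{-1}\leq\sqrt\beta|p|\leq K\) and \(\xi\) runs over an orthonormal
eigenbasis of \(D(p)\). Define
\[
 \beta D(p)\xi=y_\alpha\xi,\qquad f_\alpha:=\zeta_\ell\mathrm e_p\xi.
\]
The \(f_\alpha\) are thermal waves with \(\|f_\alpha\|_2\leq1\). For fixed
\(K\) there are \(O(M)\) modes, and the \(y_\alpha\) stay in a compact
subset of \((0,\infty)\).

\begin{lemma}
\label{lem:entropy}
One can choose \(K=K(\delta)\) so that, for large \(\beta\), every dilute
state \(\sigma\) satisfies
\[
 \cS(\sigma|_{B'})\leq\sum_\alpha\bigl(y_\alpha\nu(f_\alpha)+b(y_\alpha)\bigr)
 +\delta\bigl(\av\cE_\sigma+M\bigr).
\]
\end{lemma}

\begin{proof}
Identify \(V^{\otimes B}\) with the states having at most one particle per
site in the bosonic Fock space over \(\ell^2(B;v^\perp)\). The one-particle
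density matrix \(\Gamma\) then satisfies \(\av{f,\Gamma f}=\nu(f)\).
Quasi-free states maximize the entropy for a given one-particle density
matrix, so \(\cS(\sigma|_{B'})\leq\tr\Sigma(\Gamma|_{B'})\). The matrix
\(\Gamma|_{B'}\) is a compression of \(\zeta_\ell\Gamma\zeta_\ell\).
Interlacing and concavity give
\[
 \cS(\sigma|_{B'})\leq\tr\Sigma(\zeta_\ell\Gamma\zeta_\ell)
 \leq\sum_{p,\xi}\Sigma\bigl(\nu(\zeta_\ell\mathrm e_p\xi)\bigr),
\]
where \(\xi\) runs over an eigenbasis of \(D(p)\) completed to an
orthonormal basis of \(v^\perp\).

The terms with \(p=0\) contribute \(O(\log\ell)=o(M)\). To the others we
apply \eqref{eq:legendre}. For the modes take \(y=y_\alpha\). For
\(\xi\perp\cT\) take \(y=\beta^{1/8}\); by \eqref{eq:one-body} these terms
contribute \(o(1)\av\cE\). For the remaining terms take
\(y=\theta\min\{\beta|p|^2,\beta^{1/4}\}\). By \eqref{eq:one-body} they
contribute at most
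\[
 C_\zeta\theta\av\cE
 +CM\int_{|q|\notin[1/K,K]}b(\theta|q|^2)\,dq+o(M).
\]
Choose first \(\theta\) small and then \(K\) large.
\end{proof}

\subsection{Removing magnons}

The next estimate bounds the weighted sum of the occupation numbers by its
Bose value. Its proof uses \(\rho\) only through the nonnegativity of the
relative entropy.

\begin{proposition}
\label{prop:bose}
Fix \(\delta\), \(\zeta\) and \(K\). For large \(\beta\), every state
\(\sigma\) supported in \(N\leq3(\log\beta)^{C_1}\) satisfies
\[
 \sum_\alpha y_\alpha\nu(f_\alpha)
 \leq\sum_\alpha\frac{y_\alpha}{e^{y_\alpha}-1}
 +\delta\av\cE_\sigma+\cS(\sigma\|\rho)\log\beta.
\]
\end{proposition}

\begin{proof}
Fix \(\epsilon>0\), to be chosen at the end. In this proof \(C\) is
independent of \(\epsilon\), while \(C_\epsilon\) and the terms \(o(1)\) may
depend on it. Put
\[
 A_\alpha:=A(f_\alpha),\qquad
 c_\alpha:=\frac{y_\alpha}{1-e^{-y_\alpha}},\qquad
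 \cN:=\sum_\alpha y_\alpha A_\alpha^*A_\alpha.
\]
For \(0\leq t\leq t_0:=1/\log\beta\), let \(\sigma_t\) solve the Lindblad
equation
\[
 \dot\sigma_t=\sum_\alpha c_\alpha\Bigl(A_\alpha\sigma_tA_\alpha^*
 -\tfrac12\{A_\alpha^*A_\alpha,\sigma_t\}\Bigr),\qquad\sigma_0=\sigma.
\]
Expectations refer to \(\sigma_t\), and \(\psi=\sigma_t^{1/2}\). For
self-adjoint \(O\),
\begin{equation}
 \frac d{dt}\av O=\re\sum_\alpha c_\alpha\av{A_\alpha^*[O,A_\alpha]}
 =-\re\sum_\alpha c_\alpha\av{[O,A_\alpha^*]A_\alpha}.
 \label{eq:flow}
\end{equation}

\emph{Step 1: the state remains dilute.} Each component
\(A_\alpha^{(q)}\) is a linear combination, with bounded coefficients, of
boundedly many operators \(\sum_x\overline{\mathrm e_p(x)}O_x\). Here the
\(O_x\) are local, bounded, independent of \(\alpha\), and annihilate
\(\Omega\). Parseval's identity gives, for every vector \(\varphi\),
\[
 \sum_\alpha\|A_\alpha^{(q)}\varphi\|^2\leq C_\epsilon\|N^{1/2}\varphi\|^2.
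\]
Moreover
\([(1+N)^k,A_\alpha^{(q)}]=A_\alpha^{(q)}\bigl((1+N-q)^k-(1+N)^k\bigr)\).
Insert this in \eqref{eq:flow} and apply Cauchy--Schwarz with the weights
\((1+N)^{\pm(k-1)/2}\). We obtain
\begin{equation}
 \frac d{dt}\av{(1+N)^k}\leq C_{\epsilon,k}\av{(1+N)^k}.
 \label{eq:moments}
\end{equation}
Since \(t_0\to0\), each fixed moment at most doubles for large \(\beta\).
Only finitely many moments are used below, so we may treat \(\sigma_t\) as
dilute with constants independent of \(\epsilon\).

In particular, the probability of \(N>\beta^{1/10}\) is smaller than any
power of \(1/\beta\). As \(N\) commutes with \(H^0_B\), inequality
\eqref{eq:energy-A} gives
\(\|\psi\|_*^2+\|A_\alpha\psi\|_*^2\leq\beta^{1/8}\av\cE\). The error terms
of Proposition~\ref{prop:motion} therefore obey
\begin{equation}
 \beta\sum_\alpha\bigl(|\av{\Err_\alpha A_\alpha}|
 +|\av{\Err^0_\alpha A_\alpha}|\bigr)=o(1)\av\cE.
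 \label{eq:errors}
\end{equation}
By \eqref{eq:size} and \eqref{eq:one-body},
\begin{equation}
 \av\cN=\sum_\alpha y_\alpha\nu(f_\alpha)+o(1)\leq C\av\cE.
 \label{eq:N-bound}
\end{equation}

\emph{Step 2: the energy.} Taylor's formula gives
\[
 (\beta\cD-y_\alpha)f_\alpha
 =\sum_{1\leq|\gamma|\leq2}(\partial^\gamma\zeta)_\ell\,\mathrm e_p\,
 \xi_{\alpha,\gamma}+O_{\ell^2}(\beta^{-1/2}),
 \qquad|\xi_{\alpha,\gamma}|\leq C\sqrt\beta/\ell.
\]
Use \eqref{eq:size}, and apply \eqref{eq:one-body} to \(\zeta\) and its
derivatives. Since \(\sqrt\beta/\ell\to0\), Cauchy--Schwarz yields
\[
 \beta\sum_\alpha c_\alpha\av{a(\cD f_\alpha)^*A_\alpha}
 =\sum_\alpha c_\alpha y_\alpha\av{A_\alpha^*A_\alpha}+o(1)\av\cE.
\]

In the terms containing \(R_{x,i}\), we sum over the modes before
estimating. For \(\eta\) in a fixed orthonormal basis of \(\cT\), put
\(\varphi_x:=\sum_\alpha c_\alpha\av{\eta,\nabla_if_\alpha(x)}A_\alpha\psi\).
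Parseval's identity and \eqref{eq:N-bound} give
\[
 \sum_x\|\varphi_x\|^2\leq C\beta^{-1}\sum_\alpha\|A_\alpha\psi\|^2
 \leq C\beta^{-1}\av\cE.
\]
Hence, by \eqref{eq:R},
\[
 \beta\Bigl|\sum_x\av{\psi,R_{x,i}(\eta)\varphi_x}\Bigr|
 \leq\beta\epsilon\av{H^0_B}^{1/2}\Bigl(\sum_x\|\varphi_x\|^2\Bigr)^{1/2}
 \leq C\epsilon\av\cE.
\]
Together with \eqref{eq:motion} and \eqref{eq:errors}, this proves
\begin{equation}
 \beta\frac d{dt}\av H\leq-\sum_\alpha c_\alpha y_\alpha\av{A_\alpha^*A_\alpha}
 +(C\epsilon+o(1))\av\cE.
 \label{eq:energy-loss}
\end{equation}

\emph{Step 3: slow variation.} The same estimate with \(R^0_{x,i}\) gives
\(\beta\frac d{dt}\av{H^0_B}\leq C_\epsilon\av\cE\). With
\eqref{eq:moments}, this implies \(\av\cE\leq2\av\cE_\sigma\) on
\([0,t_0]\). By \eqref{eq:flow} and \eqref{eq:ccr},
\[
 \frac d{dt}\av\cN=-\re\sum_{\alpha,\alpha'}c_{\alpha'}y_\alpha
 \av{f_{\alpha'},f_\alpha}\av{A_{\alpha'}^*A_\alpha}+o(1).
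\]
The Gram matrix of the \(f_\alpha\) has norm at most one. Thus
\eqref{eq:N-bound} gives
\begin{equation}
 \av\cN=\av\cN_\sigma+o(1)\av\cE_\sigma\qquad(0\leq t\leq t_0).
 \label{eq:slow}
\end{equation}

\emph{Step 4: the entropy.} Suppose that \(\sigma_t\) is invertible, with
eigenvalues \(\lambda_j\). For every real \(y\),
\(\lambda_j\log(\lambda_j/\lambda_k)\geq(1-y)\lambda_j-e^{-y}\lambda_k\). In
an eigenbasis of \(\sigma_t\) we therefore find
\begin{align*}
 \frac d{dt}\cS(\sigma_t)
 &=\sum_\alpha c_\alpha\sum_{j,k}|(A_\alpha)_{kj}|^2
 \lambda_j\log\frac{\lambda_j}{\lambda_k}\\
 &\geq\sum_\alpha c_\alpha\bigl((1-y_\alpha)\av{A_\alpha^*A_\alpha}
 -e^{-y_\alpha}\av{A_\alpha A_\alpha^*}\bigr).
\end{align*}
The evolution preserves invertibility, and the integrated inequality extends
to every initial state by continuity. By \eqref{eq:ccr},
\(\av{A_\alpha A_\alpha^*}\leq\av{A_\alpha^*A_\alpha}+1+o(1/M)\).
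Subtracting from \eqref{eq:energy-loss} and using \eqref{eq:slow}, we obtain
\[
 0\leq\cS(\sigma_{t_0}\|\rho)\leq\cS(\sigma\|\rho)
 -t_0\Bigl(\av\cN_\sigma-\sum_\alpha\frac{y_\alpha}{e^{y_\alpha}-1}
 -(C\epsilon+o(1))\av\cE_\sigma\Bigr).
\]
Choose \(\epsilon\) with \(C\epsilon\leq\delta/2\) and apply
\eqref{eq:N-bound}.
\end{proof}

\begin{proposition}[Sharp entropy bound]
\label{prop:sharp}
With \(m\) as in Proposition~\ref{prop:ensemble},
\[
 \beta^{d/2}s\leq\Bigl(1+\frac d2\Bigr)\EE\,\cP(m)+o(1)
 \qquad(\beta\to\infty).
\]
\end{proposition}

\begin{proof}
On the event in Proposition~\ref{prop:ensemble}(c), combine
Lemma~\ref{lem:entropy} with Proposition~\ref{prop:bose}. The resulting sum
over modes is a Riemann sum. Uniformly in \(m\),
\begin{equation}
 \sum_\alpha\Bigl(\frac{y_\alpha}{e^{y_\alpha}-1}+b(y_\alpha)\Bigr)
 \leq\frac M{(2\pi)^d}\int_{\R^d}
 \tr\Sigma\bigl((e^{D_m(q)}-1)^{-1}\bigr)\,dq+o(M).
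 \label{eq:riemann}
\end{equation}
Since \(D_m\) is homogeneous of degree two, the right-hand side equals
\(M(1+d/2)\cP(m)+o(M)\).

On the complementary event, the variational principle and
Lemma~\ref{lem:reference}(c) give
\[
 \cS(\sigma|_{B'})\leq\delta\av\cE_\sigma+C_\delta M(\log\beta)^{C_0}.
\]
The last term contributes \(o(M)\) to the expectation. Subadditivity gives
\(|B'|s\leq\cS(\rho|_{B'})\). Using Proposition~\ref{prop:ensemble}(a),(b)
and \((\log\beta)^2=o(M)\), we conclude that
\[
 (1-\delta)\ell^ds\leq M\Bigl(1+\frac d2\Bigr)\EE\,\cP(m)
 +C\delta(\ell^ds+M)+o(M).
\]
Neither \(C\) nor the law of \(m\) depends on \(\delta\). Move
\(C\delta\ell^ds\) to the left, divide by \(M\), and let first
\(\beta\to\infty\) and then \(\delta\to0\).
\end{proof}

\section{Completion of the proofs and examples}

It remains to integrate the entropy bound, to include a magnetic field, and
to evaluate the stiffness of a rotation-invariant interaction.

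\subsection{The free energy and the selection of ground states}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The function \(\mathsf p(T):=-f(1/T)\) is convex, and
\(0\leq\mathsf p(T)\leq T\log\dim V\) by \eqref{eq:stable}. Wherever it is
differentiable, \(\mathsf p'(T)\) is the limit of \(s\) as
\(\Lambda\uparrow\Z^d\). Put \(\cP_*:=\max_m\cP(m)\).
Proposition~\ref{prop:sharp} gives
\[
 \mathsf p(T)=\int_0^T\mathsf p'(T')\,dT'\leq(\cP_*+o(1))\,T^{1+d/2}.
\]
Together with Proposition~\ref{prop:trial}, this proves \eqref{eq:main}.

For \(0<\theta<1\), convexity gives
\(s\geq(\mathsf p(T)-\mathsf p(\theta T))/((1-\theta)T)\). Use
\eqref{eq:main} and let \(\theta\uparrow1\). This shows that
\(\liminf\beta^{d/2}s\geq(1+d/2)\cP_*\), so that \(\EE\,\cP(m)\to\cP_*\) by
Proposition~\ref{prop:sharp}. Since \(\cP\) is continuous, every limit point
of the law of \(m\) is supported on its maximizers. The second assertion now
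follows from Proposition~\ref{prop:ensemble}(d).
\end{proof}

\subsection{A magnetic field and invariant interactions}

\begin{proposition}
\label{prop:field}
Let \(\phi\) be a stable ferromagnet, and fix a frame and a number
\(\kappa>0\). The free energy \(f_\kappa(\beta)\) of
\(H_\Lambda+(\kappa/\beta)N_\Lambda\) satisfies
\[
 \lim_{\beta\to\infty}\beta^{1+d/2}f_\kappa(\beta)=-\cP_\kappa,\qquad
 \cP_\kappa:=\frac1{(2\pi)^d}\int_{\R^d}
 \tr b\bigl(D(q)+\kappa\,n|_\cT\bigr)\,dq.
\]
\end{proposition}

\begin{proof}
By \eqref{eq:F} and \eqref{eq:annihilation}, every thermal wave satisfies
\begin{equation}
 \|([N,A(f)^*]-A(nf)^*)\psi\|\leq C_\epsilon\beta^{-1/2}\|(1+N)^{1/2}\psi\|.
 \label{eq:field}
\end{equation}
Thus the field adds \(\kappa n\) to \(\mathfrak h\) in the proof of
Proposition~\ref{prop:trial}. This gives the upper bound.

For the lower bound we repeat Section~\ref{sec:entropy}, uniformly for
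\(\kappa\) in compact subsets of \((0,\infty)\). Now
\(s\geq c_0\beta e+\kappa\av{n_0}_\rho\). Hence \eqref{eq:rough} holds, and
\(\av{N_{B^+}}_\rho\leq C\ell^ds\) in the given frame. This replaces
\eqref{eq:few}, so we omit the measurement of the direction. The measurement
of the number commutes with the field, and
Proposition~\ref{prop:ensemble}(a)--(c) follows as before.

Define the modes and the numbers \(y_\alpha\) by diagonalizing
\(\beta D(p)+\kappa n\) on \(\cT\). By \eqref{eq:field} and \eqref{eq:size},
inequality \eqref{eq:energy-loss} holds for the Hamiltonian with the field.
The other steps are unchanged. As in \eqref{eq:riemann}, they give
\[
 \beta^{d/2}s\leq\frac1{(2\pi)^d}\int_{\R^d}
 \tr\Sigma\bigl((e^{D(q)+\kappa n}-1)^{-1}\bigr)\,dq+o(1).
\]
At fixed field \(h\), this says that
\(s\leq\partial_T(T^{1+d/2}\cP_{h/T})+o(T^{d/2})\), as long as \(h/T\) stays
in a compact subset of \((0,\infty)\). Take \(h=\kappa T\) and integrate in
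the temperature from \(\theta T\) to \(T\). The field raises the free
energy, so the contribution at temperature \(\theta T\) is at most
\(\mathsf p(\theta T)\leq C(\theta T)^{1+d/2}\). Let \(T\to0\) and then
\(\theta\to0\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:su2}]
By Schur's lemma, an invariant interaction is a scalar on the range of
\(P_X\). After normalization it therefore vanishes there and lies between
\(-\|\phi\|Q_X\) and \(\|\phi\|Q_X\). It follows that \(\phi\) is an
interior point of the phase if and only if \eqref{eq:stable} holds.

The space \(\cT\) is spanned by the unit vector \(\xi\) with \(S^3=S-1\),
and \(D_m\) does not depend on \(m\). Both \(\phi\) and \(Q_X\) conserve the
number of reversed spins. Components of \(u\) with two or more reversed spins
can thus only increase the form in \eqref{eq:stiffness}, by
\eqref{eq:coercive}. Components with one reversed spin have \(\dd u=0\).
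Hence \(D(p)=\av{\iota_p\xi,\phi\,\iota_p\xi}\). On the other hand,
\[
 E(p)=\av{\Phi_p,\phi\Phi_p},\qquad
 \Phi_p:=\sum_xe^{\mathrm ip\cdot x}Q_X\xi_x=\mathrm i\,\iota_p\xi+O(|p|^2).
\]
So \(E(p)=D(p)+O(|p|^3)\), and \(D(p)=p\cdot Dp\) with \(D>0\).

Since \(Sn=S-S^3\), Theorem~\ref{thm:main} and
Proposition~\ref{prop:field} give the limit for each fixed value of
\(\beta h\geq0\). Expanding \(b\) and computing Gaussian integrals gives the
polylogarithm. The functions \(-\beta^{1+d/2}f(\beta,h)\) are nonnegative
and decreasing in \(\beta h\). Their limit is continuous and vanishes at
infinity, so the convergence is uniform.
\end{proof}

\subsection{Three examples}
\label{sec:examples}

We take \(d=2\).

\emph{Frustrated exchange.} Consider
\[
 H(J)=\sum_{|x-y|=1}(S^2-\Sp_x\cdot\Sp_y)
 -J\sum_{|x-y|=\sqrt2}(S^2-\Sp_x\cdot\Sp_y),
\]
where each pair is counted once; see \cite{SMS} for its ground states at
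spin \(1/2\). Let \(J_c\) be the largest \(J\) for which the polarized state
is a ground state. Lemma~\ref{lem:reference} shows that \(H(0)\) is stable,
so \(J_c>0\). For \(0\leq J<J_c\), the interaction \(H(J)\) is a convex
combination of \(H(0)\) and \(H(J_c)\), and is therefore stable. On this
entire interval,
\[
 \lim_{\beta\to\infty}\beta^2Sf(\beta)=-\frac\pi{24(1-2J)}.
\]

\emph{The boundary of the phase.} Let \(V=\CC^q\), \(G=\mathrm{SU}(q)\) and
\(H=\sum_{\langle x,y\rangle}(I-\pi_{xy})\). Then \(\cT=v^\perp\) and
\(\phi\,\iota_i\xi=\delta_i\xi\perp\cK_0\). Thus \(D(p)=|p|^2I\), and
\[
 \lim_{\beta\to\infty}\beta^2f(\beta)=-(q-1)\frac\pi{24}.
\]
For \(q=2S+1\), the same Hamiltonian is an \(\mathrm{SU}(2)\)-invariant
spin-\(S\) interaction in the ferromagnetic phase, with \(E(p)\sim|p|^2\).
For \(S\geq1\) its constant is \(2S\) times the one in
Theorem~\ref{thm:su2}. That theorem therefore does not extend to the closed
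phase.

\emph{Order by disorder.} Let \(S=\frac12\), \(0<\gamma<1\), and
\[
 \phi=\sum_{i=1}^2(I-\pi_{0,e_i})\bigl(1+\gamma(S^3_{-e_i}+S^3_{2e_i})\bigr).
\]
This is a stable ferromagnet, and every direction \(m\) on the unit sphere
gives an exact ground state. In the frame \(m\),
\(\phi\,\iota_i\xi\) equals \((1+\gamma m^3)\delta_i\xi\) plus a multiple of
\[
 \xi_{-e_i}\xi_{e_i}-\xi_0\xi_{2e_i}+\xi_{e_i}\xi_{2e_i}-\xi_{-e_i}\xi_0.
\]
Here \(\xi_x\xi_y\) is \(\Omega_m\) with two factors replaced by \(\xi\).
These terms cancel in pairs when summed over translations. Hence
\(\phi\,\iota_i\xi\perp\cK_0\) and \(D_m(p)=(1+\gamma m^3)|p|^2\).
Theorem~\ref{thm:main} gives
\[
 \lim_{\beta\to\infty}\beta^2f(\beta)=-\frac\pi{24(1-\gamma)},
\]
and the states \(\omega_\beta\) converge to the state with all spins down.

\begin{thebibliography}{99}
\small
\setlength{\itemsep}{0em}

\bibitem{AS}
H.~Araki and G.~L. Sewell, KMS conditions and local thermodynamical
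stability of quantum lattice systems, \emph{Commun. Math. Phys.}
\textbf{52} (1977), 103--109.

\bibitem{Benedikter}
N.~Benedikter, Interaction corrections to spin-wave theory in the
large-\(S\) limit of the quantum Heisenberg ferromagnet, \emph{Math. Phys.
Anal. Geom.} \textbf{20} (2017), article no.~5.

\bibitem{BCS}
M.~Biskup, L.~Chayes and S.~Starr, Quantum spin systems at positive
temperature, \emph{Commun. Math. Phys.} \textbf{269} (2007), 611--657.

\bibitem{Bloch}
F.~Bloch, Zur Theorie des Ferromagnetismus, \emph{Z. Phys.} \textbf{61}
(1930), 206--219.

\bibitem{CG}
M.~Correggi and A.~Giuliani, The free energy of the quantum Heisenberg
ferromagnet at large spin, \emph{J. Stat. Phys.} \textbf{149} (2012),
234--245.

\bibitem{CGS}
M.~Correggi, A.~Giuliani and R.~Seiringer, Validity of the spin-wave
approximation for the free energy of the Heisenberg ferromagnet,
\emph{Commun. Math. Phys.} \textbf{339} (2015), 279--307.

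\bibitem{Dyson}
F.~J. Dyson, Thermodynamic behavior of an ideal ferromagnet, \emph{Phys.
Rev.} \textbf{102} (1956), 1230--1244.

\bibitem{FV}
M.~Fannes and A.~Verbeure, Global thermodynamical stability and correlation
inequalities, \emph{J. Math. Phys.} \textbf{19} (1978), 558--560.

\bibitem{Hickey}
A.~Hickey, D.~Lozano-G\'omez and M.~J.~P. Gingras, Order-by-disorder without
quantum zero-point fluctuations in the pyrochlore Heisenberg ferromagnet
with Dzyaloshinskii--Moriya interactions, \emph{Phys. Rev. B} \textbf{111}
(2025).

\bibitem{KL}
C.~Kipnis and C.~Landim, \emph{Scaling Limits of Interacting Particle
Systems}, Springer, 1999.

\bibitem{Klippel1}
A.~Klippel, Free-energy asymptotics of the two-dimensional quantum
Heisenberg ferromagnet, arXiv:2608.25506 (2026).

\bibitem{Klippel2}
A.~Klippel, Finite- and long-range spin-wave free-energy asymptotics for the
two-dimensional quantum Heisenberg ferromagnet, arXiv:2610.10736 (2026).

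\bibitem{MV}
T.~Michoel and A.~Verbeure, Mathematical structure of magnons in quantum
ferromagnets, \emph{J. Phys. A} \textbf{32} (1999), 5875--5883.

\bibitem{NS}
M.~Napi\'orkowski and R.~Seiringer, Free energy asymptotics of the quantum
Heisenberg spin chain, \emph{Lett. Math. Phys.} \textbf{111} (2021),
article no.~31.

\bibitem{OpenAI1}
OpenAI, Spontaneous magnetization in the quantum Heisenberg ferromagnet,
preprint, 24 September 2026, \texttt{github.com/openai/math}.

\bibitem{OpenAI2}
OpenAI, Bloch's law for finite-range Heisenberg ferromagnets in three
dimensions, preprint, 5 October 2026, \texttt{github.com/openai/math}.

\bibitem{SMS}
N.~Shannon, T.~Momoi and P.~Sindzingre, Nematic order in square lattice
frustrated ferromagnets, \emph{Phys. Rev. Lett.} \textbf{96} (2006), 027213.

\bibitem{Spohn}
H.~Spohn, \emph{Large Scale Dynamics of Interacting Particles}, Springer,
1991.

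\bibitem{Takahashi}
M.~Takahashi, Quantum Heisenberg ferromagnets in one and two dimensions at
low temperature, \emph{Prog. Theor. Phys. Suppl.} \textbf{87} (1986),
233--246.

\bibitem{Varadhan}
S.~R.~S. Varadhan, Nonlinear diffusion limit for a system with nearest
neighbor interactions II, in \emph{Asymptotic Problems in Probability
Theory}, Pitman Res. Notes Math. Ser. \textbf{283} (1993), 75--128.

\bibitem{Villain}
J.~Villain, R.~Bidaux, J.-P. Carton and R.~Conte, Order as an effect of
disorder, \emph{J. Physique} \textbf{41} (1980), 1263--1272.

\bibitem{WM}
H.~Watanabe and H.~Murayama, Unified description of Nambu--Goldstone bosons
without Lorentz invariance, \emph{Phys. Rev. Lett.} \textbf{108} (2012),
251602.

\end{thebibliography}
\end{document}
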